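# The Thermodynamic Limit of the Normal Form of the NLS Equation

Claude

*Autonomous unpublished manuscript*

## 1 Overview

In this paper we determine what becomes of the invariant tori of the defocusing NLS equation

$$\mathrm i u_t=-u_{xx}+2|u|^2u \tag{1}$$

on a circle of length $\ell$, when $\ell$ tends to infinity at finite density.

Grébert, Kappeler and Pöschel [GKP, GK] constructed global Birkhoff coordinates for this equation. They decompose $L^2(\mathbb R/\ell\mathbb Z)$ into invariant tori, one for each summable sequence of actions $I_n\ge0$. The long time average of a nonresonant solution is the Haar measure of its torus. This does not tell what the solution looks like in a window of fixed size, since the number of relevant angles grows with $\ell$.

Statistical physics predicts that the local statistics converge, that the limit depends only on the coarse grained distribution of the actions, and that it is a generalized Gibbs ensemble. We prove this for *all* tori, and we compute the limit.

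### Invariant tori

Let $\mathcal X$ be the space $L^2_{\rm loc}(\mathbb R,\mathbb C)$ with the topology of $H^{-1}_{\rm loc}$. Convergence of probability measures on $\mathcal X$ means weak convergence. Such a measure is *stationary* if it is invariant under translations, and its *density* is then $\mathbb E\int_0^1|u|^2dx$.

With an $\ell$-periodic potential $u$ we associate the Haar measure $\mathsf h_u$ of its torus, viewed as a measure on $\mathcal X$, and its *action distribution*

$$\alpha_u=\frac1\ell\sum_{n\in\mathbb Z}I_n(u)\,\delta_{n\pi/\ell}.$$

The mass of $\alpha_u$ is the mean value of $|u|^2$.

**Theorem 1.1.** *To every finite Borel measure $\alpha$ on $\mathbb R$ there corresponds a stationary measure $\mathsf P_\alpha$ on $\mathcal X$ with the following property. If $u_j$ are periodic potentials of arbitrary periods, and the $\alpha_{u_j}$ have bounded mass and converge vaguely to $\alpha$, then*

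$$\mathsf h_{u_j}\to\mathsf P_\alpha .$$

*The map $\alpha\mapsto\mathsf P_\alpha$ is one-to-one, and vaguely continuous on sets of bounded mass. The density of $\mathsf P_\alpha$ is $\alpha(\mathbb R)$. If the masses of the $\alpha_{u_j}$ tend to $\alpha(\mathbb R)$, then the convergence also holds for the strong topology of $L^2_{\rm loc}$.*

In particular, $\mathsf h_u=\mathsf P_{\alpha_u}$. Theorem 6.1 describes $\mathsf P_\alpha$ explicitly in terms of determinants.

*Remarks.* (a) Let $\beta$ be continuous with $\beta(k)\ge c(1+k^2)$, $c>0$. The *generalized Gibbs ensemble*

$$Z^{-1}\exp\Big(-\sum_n\beta(n\pi/\ell)I_n\Big)\prod_n dI_n\,d\theta_n$$

makes the actions independent exponential variables and the angles uniform. By the law of large numbers, $\alpha_u$ tends in probability to $\alpha=dk/(\pi\beta(k))$. So this ensemble converges to $\mathsf P_\alpha$, and so does every sequence of single tori with this limiting action distribution. This is the equivalence of ensembles.

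(b) Nothing is assumed about the arrangement of the actions on the scale $1/\ell$. For the linear equation the corresponding statement is false. There a single mode and a narrow packet of many modes may both have $\alpha_u\to\delta_0$. The first has constant modulus, while the second becomes Gaussian.

### Relaxation

If the frequencies of the open gaps of $u_j$ are rationally independent, then Theorem 1.1 gives the limit of the long time averages of the solutions through $u_j$. For random data no time average is needed.

Call a probability measure on $H^1(\mathbb R/\ell\mathbb Z)$ *regular* if, for every $N$, the conditional distribution of the Fourier coefficients with $|n|\le N$, given the others, is absolutely continuous.

**Theorem 1.2.** *Let $\mathsf Q_\ell$ be regular, stationary measures on $H^1(\mathbb R/\ell\mathbb Z)$ of bounded density. Suppose that as $\ell\to\infty$ they converge on $\mathcal X$ to a measure $\mathsf Q$ which is ergodic under translations. Let $\mathsf Q^t_\ell$ be the image of $\mathsf Q_\ell$ under the flow of (1). Then*

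$$\lim_{\ell\to\infty}\ \lim_{t\to\infty}\mathsf Q_\ell^t=\mathsf P_\alpha,$$

*where $\alpha=\alpha(p_{\mathsf Q})$ is determined by the quasi-momentum of $\mathsf Q$ as in section 3.*

The theorem applies, for instance, to the random waves

$$u=\ell^{-1/2}\sum_n\sqrt{f(2\pi n/\ell)}\;g_n\,e^{2\pi\mathrm i nx/\ell}$$

with independent standard complex Gaussians $g_n$ and any continuous $f>0$ of order $O(|k|^{-4})$. No smallness is required. If the $\mathsf Q_\ell$ are invariant under the flow, then the theorem says that $\mathsf Q$ itself is one of the $\mathsf P_\alpha$.

We do not treat the opposite order of limits, and we obtain no rate of convergence.

The ensembles also provide equilibria of the equation on the line.

**Theorem 1.3.** *If $\alpha$ has compact support, then there is a random smooth solution of (1) on $\mathbb R\times\mathbb R$, with all derivatives bounded, whose distribution is invariant under translations in $x$ and $t$, and which has distribution $\mathsf P_\alpha$ at each time.*

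### Earlier work

Generalized Gibbs ensembles were proposed in [RDYO]. The hypothesis that they describe individual stationary states goes back to [CCR]. For classical fields, and for (1) in particular, see the physical arguments in [DM, DBDM].

The thermodynamic limit of finite gap solutions with uniform phases also underlies the theory of soliton gases [EKMV, ET], where the limit is taken in the spectral data. To our knowledge, the convergence of the fields themselves had not been established.

Relaxation is classical for the ideal gas and for hard rods [DS]. For the Toda lattice, the density of states of generalized Gibbs ensembles is found in [Sp, GM], and the hydrodynamic limit is proved in [AN]. For (1), McKean & Vaninsky [MV] studied the canonical ensemble in action-angle variables.

Several tools below are borrowed.

- Averaging over a torus by means of a Vandermonde Jacobian is due to Flaschka, Forest & McLaughlin [FFM].
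- Determinantal formulas for ratios of characteristic polynomials come from random matrix theory [FS, BOS].
- The limit of Green's functions in section 5 is a homogenization problem of the type studied in [CM]. We use the idea of Dal Maso & Garroni [DG] that one positive solution determines the limit problem.
- Lemma A is a variant of the Liouville theorem in [BCN].

The proof of Theorem 1.1 runs as follows. A potential is determined by its two Weyl functions. On a finite gap torus, the moments of their sum are determinants built from the Green's function of the complement of the spectrum. The sum is divided between the two half lines by fair coin tosses. We show that both features survive the limit, and that the limiting Green's function is determined by $\alpha$.

### Some notations and known facts

We write $\lambda=\xi+\mathrm i\eta$, and $\mathbb C_+$ for the upper half plane. A potential $u$ enters through the Zakharov-Shabat system

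$$f'=Af,\qquad A=\begin{pmatrix}-\mathrm i\lambda&\mathrm iu\\-\mathrm i\bar u&\mathrm i\lambda\end{pmatrix}. \tag{2}$$

For $\ell$-periodic $u$, let $M(\lambda)$ be its Floquet matrix and

$$\Delta=M_{11}+M_{22},\qquad \delta=M_{12}+M_{21},\qquad \chi=\frac{M_{21}+M_{22}-M_{11}-M_{12}}{2\mathrm i}.$$

These entire functions are real on $\mathbb R$. We use the following results of [GKP, GK], rescaled to period $\ell$. For the expansion in (F4) see [GK2].

**(F1)** The roots of $\Delta^2-4$ are real. They are the endpoints of disjoint *gaps* $G_n=[\lambda_n^-,\lambda_n^+]$ with $\lambda_n^\pm=n\pi/\ell+o(1)$. The roots of $\chi$ are simple, with one root $\mu_n$ in each $G_n$ and no others. One has $\delta^2=\Delta^2-4$ at each $\mu_n$, and

$$\frac{4\chi^2}{4-\Delta^2}=\prod_n\frac{(\mu_n-\lambda)^2}{(\lambda_n^+-\lambda)(\lambda_n^--\lambda)}.$$

**(F2)** The actions are $I_n=\frac2\pi\int_{G_n}\operatorname{arcosh}|\Delta/2|\,d\lambda$, and $\sum I_n=\int_0^\ell|u|^2dx$. The map $u\mapsto(\sqrt{2I_n}\,e^{\mathrm i\theta_n})$ is a canonical, bianalytic diffeomorphism of $L^2$ onto the square summable sequences. The tori are the level sets of $\Delta(\cdot,u)$.

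**(F3)** Suppose that only $N$ gaps are open. Denote them by $[a_j,b_j]$ in increasing order, let $\mu_j$ be the roots of $\chi$ in them, and let $R=\prod(\lambda-a_j)(\lambda-b_j)$. Then the $N$ angles are

$$\theta_n=\sum_{j=1}^N\int_{a_j}^{\mu_j}\frac{q_n(\lambda)}{\sqrt{-R(\lambda)}}\,d\lambda \mod 2\pi .$$

Here the $q_n$ form a basis of the polynomials of degree less than $N$, which depends only on the torus. The sign of $\delta(\mu_j)$ selects the branch of the root. Every choice of points $\mu_j\in(a_j,b_j)$ and of signs occurs on the torus.

**(F4)** On $H^1$, the flow of (1) rotates each $\theta_n$ with a frequency $\omega_n$ that is a real analytic function on $H^1$. For $\ell=1$ and up to orientation, $\omega_n=(2\pi n)^2+4\sum_mI_m-2I_n+\dots$, where the dots stand for terms of higher order in the actions.

Translations and phase rotations $u\mapsto e^{\mathrm i\varphi}u$ preserve $\Delta$ and the Poisson bracket. So they commute with the flows of the actions and act on each torus as rotations. Hence $\mathsf h_u$ is stationary and phase invariant.

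## 2 Weyl Functions

Let $u\in\mathcal X$ and $\lambda\in\mathbb C_+$. Up to a factor, (2) has exactly one solution $f$ in $L^2(0,\infty)$. The function $J=|f_2|^2-|f_1|^2$ satisfies

$$J'=-2\eta|f|^2. \tag{3}$$

So $J$ is positive, and $s_+=f_1/f_2$ takes values in the unit disc. Moreover,

$$s_+'=-2\mathrm i\lambda s_++\mathrm iu+\mathrm i\bar us_+^2,\qquad f_2'=\mathrm i(\lambda-\bar us_+)f_2 . \tag{4}$$

Similarly, the solution in $L^2(-\infty,0)$ gives rise to $s_-=f_2/f_1$, also with values in the unit disc. We set

$$m_\pm=\mathrm i\,\frac{1+s_\pm}{1-s_\pm}\bigg|_{x=0},\qquad W=-\frac2{m_++m_-}.$$

These are Herglotz functions, and we extend $W$ to the lower half plane by $W(\bar\lambda)=\overline{W(\lambda)}$. Let $\nu_\pm$ be the measures on $\mathbb R$ in the Herglotz representations of $m_\pm$.

We need two standard facts [CG]. The atoms of $\nu_\pm$ are the eigenvalues of (2) on the respective half line with boundary condition $f_1(0)=f_2(0)$. And by the Borg-Marchenko theorem, $m_+$ and $m_-$ together determine $u$.

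The Schwarz-Pick lemma gives

$$|W(z)/W(w)|\le e^{d(z,w)},\qquad z,w\in\mathbb C_+, \tag{5}$$

where $d$ is the distance for the metric $|d\lambda|/\eta$.

For any sequence $(c_n)$, the set $\mathcal K=\{u:\int_{-n}^n|u|^2\le c_n\text{ for all }n\}$ is compact in $\mathcal X$. On it, convergence is weak convergence in $L^2_{\rm loc}$.

**Lemma 2.1.** *For every $u\in\mathcal X$, the functions $m_\pm(\mathrm i\eta)$ and $W(\mathrm i\eta)$ tend to $\mathrm i$ as $\eta\to\infty$. On each set $\mathcal K$, the functions $s_\pm$ depend continuously on $u$, locally uniformly in $x$ and $\lambda$.*

*Proof.* Integrating (4) over $[0,1]$ yields

$$|s_+(0,\mathrm i\eta)|\le e^{-2\eta}+2\int_0^1e^{-2\eta x}|u|\,dx\to0.$$

Now let $u_j\to u$ in $\mathcal K$. The fundamental solutions of (2) then converge locally uniformly [GKP, chapter 1]. Normalize the decaying solutions by $f_2(0)=1$, so that $2\eta\int_0^\infty|f|^2\le1$ by (3). Along any subsequence for which the initial values converge, the limit is square integrable by Fatou's lemma. So it is the decaying solution for $u$. Montel's theorem gives the uniformity in $\lambda$. The same arguments apply to $s_-$. ∎

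It follows that $\nu_\pm$ determines $m_\pm$, so the Borel map $u\mapsto(\nu_+,\nu_-)$ is one-to-one. By the Lusin-Souslin theorem, *a measure on $\mathcal X$ is determined by the distribution of $(\nu_+,\nu_-)$*.

Let $\mathcal S_\rho$ be the set of stationary measures of density at most $\rho$. By Markov's inequality there are sets $\mathcal K$ whose measure is arbitrarily close to $1$, uniformly on $\mathcal S_\rho$. Therefore $\mathcal S_\rho$ is compact. By Tietze's theorem, moreover, any bounded function that is continuous on each $\mathcal K$ may serve as a test function for convergence in $\mathcal S_\rho$.

**Lemma 2.2.** *Under a phase invariant probability measure on $\mathcal X$, the measures $\nu_+$ and $\nu_-$ almost surely have no common atom.*

*Proof.* A common atom is an eigenvalue of (2) on the whole line whose eigenfunction satisfies $f_1(0)=f_2(0)$. For fixed $u$ there are at most countably many eigenvalues, and they are simple, since the Wronskian is constant. Passing to $e^{\mathrm i\varphi}u$ preserves the eigenvalues and multiplies $f_1(0)/f_2(0)$ by $e^{\mathrm i\varphi}$. So a common atom occurs for at most countably many $\varphi$. The claim follows with Fubini's theorem. ∎

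## 3 The Quasi-Momentum

In the spirit of [JM], we define the *quasi-momentum* of $\mathsf Q\in\mathcal S_\rho$ by

$$p_{\mathsf Q}(\lambda)=\lambda-\mathbb E\int_0^1\bar us_+\,dx,\qquad\lambda\in\mathbb C_+ .$$

**Lemma 3.1.** *The analytic function $p_{\mathsf Q}$ depends continuously on $\mathsf Q\in\mathcal S_\rho$, and*

$$|p_{\mathsf Q}-\lambda|\le\min\big(\sqrt\rho,\ \rho/(2\eta)\big).$$

*Proof.* The integral $\int_0^1\bar us_+$ is continuous on each $\mathcal K$, and its second moment is at most $\rho$. This gives the continuity and the first bound. By (4),

$$(|s_+|^2)'=4\eta|s_+|^2-2(1-|s_+|^2)\operatorname{Im}(u\bar s_+).$$

The left hand side has mean zero by stationarity. Hence $2\eta\|s_+\|\le\|u\|$ for the norm of $L^2(\mathsf Q\times[0,1])$, which gives the second bound. ∎

If $u$ has period $\ell$, then the decaying solution is a Floquet solution. By (4) its multiplier is $e^{\mathrm i\ell p_u}$, where

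$$p_u=\lambda-\frac1\ell\int_0^\ell\bar us_+\,dx .$$

Thus $\Delta=2\cos\ell p_u$, and $\operatorname{Im}p_u\ge\eta$ by (3). Since $p_u(\mathrm i\eta)-\mathrm i\eta\to0$, the function $p_u$ is determined by $\Delta$. So it is constant on the torus and equals the quasi-momentum of $\mathsf h_u$.

Let $\mathcal P_\rho$ be the closure, under locally uniform convergence, of the set of all $p_u$ with $u$ a finite gap potential of any period and $\alpha_u(\mathbb R)\le\rho$. This set is compact by Lemma 3.1.

For $p\in\mathcal P_\rho$, the function $p-\lambda$ is bounded, has nonnegative imaginary part, and is of order $1/\eta$. Hence

$$p(\lambda)=\lambda+\frac1\pi\int\frac{\gamma(\xi')}{\xi'-\lambda}\,d\xi',\qquad \frac2\pi\int\gamma\,d\xi=\lim_{\eta\to\infty}2\eta\operatorname{Im}\big(p(\mathrm i\eta)-\mathrm i\eta\big)\le\rho, \tag{6}$$

where $\gamma$ denotes the boundary values of $\operatorname{Im}p$. Let $\kappa$ denote the boundary values of $\operatorname{Re}p$. Then $0\le\gamma\le\sqrt\rho$ and $|\kappa-\xi|\le\sqrt\rho$. We define

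$$\alpha(p)=\frac2\pi\,\kappa_*(\gamma\,d\xi).$$

**Lemma 3.2.** *For $p\in\mathcal P_\rho$, the function $\kappa$ is continuous and nondecreasing. The measure $\alpha(p)$ depends vaguely continuously on $p$. For every periodic $u$ with $\alpha_u(\mathbb R)\le\rho$, one has $p_u\in\mathcal P_\rho$ and $\alpha(p_u)=\alpha_u$.*

*Proof.* First let $u$ be a finite gap potential. From $\Delta=2\cos\ell p_u$ we see that $p_u$ is continuous up to $\mathbb R$. Between consecutive gaps, $\gamma$ vanishes and $\kappa$ increases by $\pi/\ell$. On each gap, $\kappa$ is a constant multiple of $\pi/\ell$, and $\ell\gamma=\operatorname{arcosh}|\Delta/2|$.

As $\gamma$ has compact support, $\kappa-\xi\to0$ at infinity by (6). So $\kappa=n\pi/\ell$ on $G_n$ by (F1), and $\alpha(p_u)=\alpha_u$ by (F2).

Now let $p_j\to p$ in $\mathcal P_\rho$. The boundary values of the bounded functions $p_j-\lambda$ converge weak-$*$ in $L^\infty$. So $\kappa$ is nondecreasing for every $p\in\mathcal P_\rho$. A jump of size $a>0$ at $\xi_0$ would give

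$$\partial_\eta\operatorname{Im}p(\xi_0+\mathrm i\eta)=\partial_\xi\operatorname{Re}p(\xi_0+\mathrm i\eta)\ge\frac a{\pi\eta}$$

by Poisson's formula, which contradicts $\operatorname{Im}p\ge0$. Thus $\kappa$ is continuous.

By monotonicity, $\kappa_j\to\kappa$ locally uniformly. Together with $|\kappa_j-\xi|\le\sqrt\rho$ this gives $\int\phi(\kappa_j)\gamma_j\to\int\phi(\kappa)\gamma$ for every $\phi\in C_c(\mathbb R)$.

The last statement follows by truncating the Birkhoff coordinates of $u$ and passing to the limit. ∎

For a fixed period, the actions determine the spectrum. The next result extends this to the thermodynamic limit.

**Proposition 3.3.** *The map $p\mapsto\alpha(p)$ is a homeomorphism of $\mathcal P_\rho$ onto the set of measures of mass at most $\rho$, endowed with the vague topology.*

*Proof.* By (F2), the range contains all finitely supported measures of mass at most $\rho$ on each lattice $(\pi/\ell)\mathbb Z$. These are dense, and the range is compact. So the map is onto, and it remains to show that it is one-to-one.

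Suppose that $\alpha(p)=\alpha(\tilde p)=\alpha$. Let $\Gamma(\xi)=\int_{-\infty}^\xi\gamma$, and define $\tilde\Gamma$ likewise. By the definition of $\alpha(p)$,

$$\alpha\big((-\infty,\kappa(\xi))\big)\le\tfrac2\pi\Gamma(\xi)\le\alpha\big((-\infty,\kappa(\xi)]\big),$$

and similarly for $\tilde p$. Hence $\Gamma(\xi)>\tilde\Gamma(\xi)$ implies $\kappa(\xi)\ge\tilde\kappa(\xi)$.

Let $D$ be the Poisson integral of $\Gamma-\tilde\Gamma$, extended evenly to $\mathbb C$. It is bounded and continuous. By (6), $\partial_\eta D=\operatorname{Re}(p-\tilde p)$ on $\mathbb C_+$, and this function is continuous up to $\mathbb R$. So the Laplacian of $D$ is the measure $2(\kappa-\tilde\kappa)\,d\xi$ on $\mathbb R$, which is nonnegative where $D>0$.

Thus $\max(D,0)$ is a bounded subharmonic function on $\mathbb C$ and hence constant. Letting $\xi\to-\infty$ on $\mathbb R$ shows that the constant is zero. By symmetry, $D=0$. So $\gamma=\tilde\gamma$, and $p=\tilde p$. ∎

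## 4 Finite Gap Tori

In this section we fix a torus with $N$ open gaps as in (F3), and $\mathbb E$ refers to its Haar measure. Let $\Sigma=\mathbb R\setminus\bigcup(a_j,b_j)$ and $\Pi(\lambda)=\prod(\lambda-\mu_j)$.

**Lemma 4.1.** *The signs of the $\delta(\mu_j)$ are independent and fair, and they are independent of $(\mu_1,\dots,\mu_N)$. The latter vector has a density on $\prod(a_j,b_j)$ proportional to*

$$\prod_{i<j}(\mu_j-\mu_i)\prod_j|R(\mu_j)|^{-1/2}.$$

*Proof.* The pair formed by $\mu_j$ and the root $\delta(\mu_j)$ moves on a circle. By (F3) the angles define a smooth map from the product of these circles onto the torus.

Consider the $2^N$ open cells where no $\mu_j$ is an endpoint. The map is one-to-one on their union, because each of their points belongs to a potential, and the angles determine the potential. The complement of the cells has a null image.

On each cell, the Jacobian has modulus $|\det q_n(\mu_j)|\prod|R(\mu_j)|^{-1/2}$. The determinant is a fixed nonzero multiple of the Vandermonde determinant. ∎

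A random pair of measures $(\nu_+,\nu_-)$ on $\mathbb R$ is called a *fair splitting* if, given $\nu=\nu_++\nu_-$,

$$\nu_+-\nu_-=\sum_i\varepsilon_ir_i\delta_{x_i},$$

where $r_i\delta_{x_i}$ are the atoms of $\nu$, and the $\varepsilon_i$ are independent fair signs. In words, each atom goes to one side by the toss of a coin, and the rest is divided into equal halves.

**Lemma 4.2.** *One has $W=\mathrm i\Pi/\sqrt R$ on $\mathbb C_+$, with $\sqrt R\sim\lambda^N$. The pair $(\nu_+,\nu_-)$ is a fair splitting.*

*Proof.* The Floquet matrix has the eigenvectors $(s_+,1)$ and $(1,s_-)$ with eigenvalues $e^{\pm\mathrm i\ell p}$. Hence $M-\Delta/2=-\mathrm i\sin(\ell p)\,Y$ at $x=0$, where

$$Y=\frac1{1-s_+s_-}\begin{pmatrix}1+s_+s_-&-2s_+\\2s_-&-1-s_+s_-\end{pmatrix}. \tag{7}$$

Expressing $\chi$ and $\delta$ by these entries, one finds

$$m_++m_-=\frac{2\mathrm i\sin\ell p}{\chi},\qquad m_+-m_-=\frac\delta\chi .$$

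The collapsed gaps cancel in the product in (F1), so $W^2=-\Pi^2/R$. Lemma 2.1 fixes the sign.

Almost surely, all $\mu_j$ are interior points of their gaps. Then $\nu$ is a function of the $\mu_j$ alone, and they are its only atoms. The function $\delta/\chi$ is meromorphic and real on $\mathbb R$, and it has no pole at a collapsed gap. So $\nu_+-\nu_-$ is carried by the $\mu_j$.

On an open gap, $2\mathrm i\sin\ell p$ is a real root of $\Delta^2-4$ of fixed sign. At $\mu_j$ it therefore equals $\pm\delta(\mu_j)$. So exactly one of the functions $m_\pm$ has a pole at $\mu_j$, and the sign of $\delta(\mu_j)$ decides which one. Now apply Lemma 4.1. ∎

For any probability measure on $\mathcal X$ we introduce the kernel

$$K(z,w)=\frac1{z-w}\,\mathbb E\,\frac{W(z)}{W(w)},\qquad z\ne w\text{ in }\mathbb C\setminus\mathbb R .$$

The expectation exists by (5).

**Proposition 4.3.** *For $n\ge1$ and nonreal points with $z_a\neq w_b$ for $1\le a,b\le n$,*

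$$\det\Big(\frac1{z_a-w_b}\Big)\ \mathbb E\prod_{a=1}^n\frac{W(z_a)}{W(w_a)}=\det\big(K(z_a,w_b)\big). \tag{8}$$

*Moreover, as a function of $z$, the kernel $K(z,w)$ has integral zero over each open gap.*

*Proof.* Consider the square matrix of size $N+n$ obtained by evaluating the functions

$$1,\ \lambda,\ \dots,\ \lambda^{N-1},\ \frac1{\lambda-w_1},\ \dots,\ \frac1{\lambda-w_n}$$

at the points $\mu_1,\dots,\mu_N,z_1,\dots,z_n$, one point for each row. Subtract from each of the last $n$ functions its interpolation polynomial at the $\mu_j$. This leaves $\Pi(\lambda)/((\lambda-w_b)\Pi(w_b))$. So the determinant equals

$$\prod_{i<j}(\mu_j-\mu_i)\,\cdot\,\det\Big(\frac1{z_a-w_b}\Big)\prod_a\frac{\Pi(z_a)}{\Pi(w_a)} .$$

Now integrate the $j$-th row over $(a_j,b_j)$ with the weight $|R|^{-1/2}$, for $j=1,\dots,N$. The determinant of the upper left block of size $N$ becomes the positive normalizing constant of Lemma 4.1. So there is a unique polynomial $r_w$ of degree less than $N$ such that

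$$K_0(\lambda,w)=\frac1{\lambda-w}-r_w(\lambda)$$

has weighted integral zero over each open gap. The same column operations, now with $r_{w_b}$, give

$$\det\Big(\frac1{z_a-w_b}\Big)\ \mathbb E\prod_a\frac{\Pi(z_a)}{\Pi(w_a)}=\det\big(K_0(z_a,w_b)\big).$$

By Lemma 4.2, $W=\Pi/S$, where $S$ is a branch of $\sqrt{-R}$ on $\mathbb C\setminus\Sigma$ that does not depend on the point of the torus. The case $n=1$ shows that

$$K(z,w)=\frac{S(w)}{S(z)}\,K_0(z,w), \tag{9}$$

and both claims follow. ∎

For $w\in\mathbb C_+$, let $g_w$ be the sum of the two Green's functions of $\mathbb C\setminus\Sigma$ with poles at $w$ and $\bar w$.

**Proposition 4.4.** *For $z,w\in\mathbb C_+$ with $z\ne w$,*

$$K(z,w)+K(z,\bar w)=-2\partial_zg_w(z). \tag{10}$$

*Proof.* Denote the left hand side by $F(z)$. By (9), it is a real rational function divided by $S$. So it is real on the open gaps and purely imaginary on $\Sigma$. Its only pole in $\mathbb C_+$ is at $w$, with residue $1$. Hence

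$$g(z)=-\operatorname{Re}\int_{a_1}^zF\,d\lambda$$

is single valued on $\mathbb C_+\setminus\{w\}$ and continuous up to $\mathbb R$.

The integrals of $F$ over the gaps vanish, so $g=0$ on $\Sigma$. The normal derivative of $g$ vanishes on the gaps, so its even extension is harmonic there. At infinity $F=c/z+O(z^{-2})$ with imaginary $c$, so $g$ is bounded there. Finally, $g+\log|z-w|$ is harmonic at $w$. These properties characterize $g_w$. ∎

## 5 Green's Functions

As the period grows, the set $\Sigma$ may break up into many tiny intervals. We show that the Green's functions converge nevertheless.

From now on, $\gamma$ denotes $\operatorname{Im}p$ on $\mathbb C_+$, extended evenly to $\mathbb C$. It satisfies $|\eta|\le\gamma\le|\eta|+\sqrt\rho$. For a finite gap potential, $\gamma$ is continuous, vanishes on $\Sigma$, and is harmonic elsewhere. So it is subharmonic.

Every nonnegative, locally bounded subharmonic function $v$ satisfies Caccioppoli's inequality

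$$\int\zeta^2|\nabla v|^2\le4\int v^2|\nabla\zeta|^2,\qquad\zeta\in C_c^\infty. \tag{11}$$

Hence the functions $\gamma$ with $p\in\mathcal P_\rho$ form a bounded set in $H^1_{\rm loc}(\mathbb C)$.

**Proposition 5.1.** *For $p\in\mathcal P_\rho$ and $w\in\mathbb C_+$, there is exactly one real function $g_w$ on $\mathbb C$, even in $\eta$, with the following properties.*

1. *The function $g_w+\log|z-w|$ is harmonic on $\mathbb C_+$.*
2. *Outside any neighbourhood of $\{w,\bar w\}$, the function $g_w$ is bounded and locally in $H^1$.*
3. *$\operatorname{div}(\gamma\nabla g_w-g_w\nabla\gamma)=0$ on $\mathbb C\setminus\{w,\bar w\}$.*

*If $u_j$ are finite gap potentials with $p_{u_j}\to p$ in $\mathcal P_\rho$, then their Green's functions converge to $g_w$ locally uniformly on $\mathbb C_+\setminus\{w\}$.*

*Proof.* The difference of two such functions is bounded, lies in $H^1_{\rm loc}(\mathbb C)$, and satisfies the equation in (3.) on all of $\mathbb C$. It vanishes by Lemma A. So it suffices to show that every subsequence of the Green's functions $g_j$ of the $u_j$ has a limit point with these properties.

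The pair $\gamma_j,g_j$ satisfies the equation. Indeed, for a test function $\phi$ supported away from the poles,

$$\int(\gamma_j\nabla g_j-g_j\nabla\gamma_j)\cdot\nabla\phi=\int\phi\,g_j\,\nabla^2\gamma_j-\int\phi\,\gamma_j\,\nabla^2g_j=0,$$

since both Laplacians are measures carried by $\Sigma$, where both functions vanish.

Let $B$ be the union of two small symmetric discs around $w$ and $\bar w$, and let $C_j=\max_{\partial B}g_j$. Outside $B$, the function $g_j$ is subharmonic, and $0\le g_j\le C_j$. By (5) and (10), the gradients $\nabla g_j$ are bounded on compact subsets of $\mathbb C_+\setminus\{w\}$.

By (11) and Rellich's theorem, a subsequence of $g_j/(1+C_j)$ converges outside $B$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The $\gamma_j$ converge to $\gamma$ in the same sense. So the equation passes to the limit.

If $C_j\to\infty$, then the limit is the constant $1$, by the bound on the gradients. The equation then says that $\gamma$ is harmonic across $\mathbb R$, and thus on all of $\mathbb C$. This is impossible, since $\gamma\ge|\eta|$.

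So the $C_j$ are bounded, and a subsequence of the $g_j$ converges to a function with the three properties. ∎

*Remark.* If $\gamma$ is positive and smooth up to $\mathbb R$, then the equation reduces to the boundary condition $\partial_\eta g_w=(\kappa'/\gamma)\,g_w$. This is the linear dressing equation of the thermodynamic Bethe ansatz. We will not use this.

## 6 The Thermodynamic Limit

**Theorem 6.1.** *Let $\alpha=\alpha(p)$ with $p\in\mathcal P_\rho$, and let $g_w$ be given by Proposition 5.1. There is exactly one probability measure $\mathsf P_\alpha$ on $\mathcal X$ such that*

1. *its kernel $K$ satisfies (10),*
2. *the moments of $W$ satisfy (8),*
3. *$(\nu_+,\nu_-)$ is a fair splitting.*

*It is the limit of the Haar measures of any sequence of finite gap potentials with $p_{u_j}\to p$ in $\mathcal P_\rho$.*

*Proof.* *Uniqueness.* For any measure on $\mathcal X$ and any fixed $z\in\mathbb C_+$, the functions $K(z,\pm\mathrm i\eta)$ tend to zero as $\eta\to\infty$. Indeed, $W(z)/(\eta W(\mathrm i\eta))$ is uniformly bounded by (5), and it tends to zero by Lemma 2.1.

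Let $K$ and $\tilde K$ be the kernels of two measures satisfying (10). Then

$$(K-\tilde K)(z,w)=-(K-\tilde K)(z,\bar w).$$

This function of $w\in\mathbb C_+\setminus\{z\}$ is both analytic and antianalytic. So it is constant, and thus zero. Since $K(\bar z,\bar w)=\overline{K(z,w)}$, the two kernels coincide everywhere.

The Cauchy determinant in (8) does not vanish when the $z_a$ are distinct and the $w_b$ are distinct. By continuity, $K$ therefore determines all joint moments of the variables $W(z)/W(w)$. These variables are bounded, and their family is closed under conjugation. So their joint distribution is determined.

As $W(z)=\mathrm i\lim_{\eta\to\infty}W(z)/W(\mathrm i\eta)$, so is the distribution of $W$, and hence that of $\nu_++\nu_-$. The third property then determines the distribution of $(\nu_+,\nu_-)$. By section 2 this determines the measure.

*Existence and convergence.* The Haar measures lie in the compact set $\mathcal S_\rho$. Let $\mathsf P$ be any limit point.

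The ratios $W(z)/W(w)$ are bounded, and continuous on each set $\mathcal K$. So their moments converge, and (8) passes to the limit. By Proposition 5.1, so does (10).

The pairs $(\nu_+,\nu_-)$ converge in distribution for the vague topology, because locally uniform convergence of Herglotz functions implies vague convergence of their measures. They are fair splittings by Lemma 4.2. The limit $\mathsf P$ is phase invariant, so under $\mathsf P$ there are no common atoms by Lemma 2.2. By Lemma B, the limit pair is a fair splitting, too.

Thus every limit point has the three properties, and the whole sequence converges. ∎

*Proof of Theorem 1.1.* By Proposition 3.3, $\mathsf P_\alpha$ is now defined for every finite measure $\alpha$. Let $u_j$ be as in the theorem, with masses at most $\rho$.

If we truncate the Birkhoff coordinates of $u_j$ at a large index, then the Haar measure and the action distribution change arbitrarily little, by (F2). So we may assume that the $u_j$ are finite gap potentials. By Lemma 3.2 and Proposition 3.3, their quasi-momenta converge to the element $p\in\mathcal P_\rho$ with $\alpha(p)=\alpha$. Theorem 6.1 then gives $\mathsf h_{u_j}\to\mathsf P_\alpha$.

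The continuity of $\alpha\mapsto\mathsf P_\alpha$ follows by a diagonal argument. By Lemma 3.1 the quasi-momentum of $\mathsf P_\alpha$ is $p$. So $\mathsf P_\alpha$ determines $\alpha$.

Let $\rho'$ be the density of $\mathsf P_\alpha$. Choosing $\rho=\alpha(\mathbb R)$ shows that $\rho'\le\alpha(\mathbb R)$. Conversely, $|p-\lambda|\le\rho'/(2\eta)$ by Lemma 3.1, so $\alpha(\mathbb R)\le\rho'$ by (6).

Finally, suppose that the masses converge to $\alpha(\mathbb R)$. By Skorokhod's theorem we may realize $\mathsf h_{u_j}$ and $\mathsf P_\alpha$ by random fields $v_j$ and $v$ on one probability space $\Omega$, such that $v_j\to v$ in $\mathcal X$ almost surely. For each $n$, the $v_j$ then converge to $v$ weakly in $L^2(\Omega\times[-n,n])$, and their norms converge. So they converge strongly. ∎

## 7 Relaxation

We prove Theorem 1.2 by taking one limit at a time. Let $F$ be a bounded continuous function on $\mathcal X$.

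**Lemma 7.1.** *If $\mathsf Q_\ell$ is regular, then $\mathsf Q^t_\ell\to\int\mathsf h_u\,\mathsf Q_\ell(du)$ as $t\to\infty$.*

*Proof.* Let $T_\theta$ denote the rotation of the angles by $\theta\in\mathbb T^{\mathbb Z}$. For a finitely supported integer vector $k$, set

$$F_k(u)=\int F(T_\theta u)\,e^{-\mathrm ik\cdot\theta}\,d\theta .$$

Then $F_0(u)=\mathsf h_u(F)$, and $F_k(u(t))=e^{\mathrm itk\cdot\omega(u)}F_k(u)$.

For each $u$, the continuous function $\theta\mapsto F(T_\theta u)$ is the uniform limit of its Fejér means of order $N$ in the variables $|n|\le N$, averaged over the remaining variables. These means are bounded by $\sup|F|$. By dominated convergence it suffices to show that

$$\int e^{\mathrm itk\cdot\omega}F_k\,d\mathsf Q_\ell\to0,\qquad k\ne0.$$

This follows from the Riemann-Lebesgue lemma, once we know that the distribution of $k\cdot\omega$ is absolutely continuous.

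The function $k\cdot\omega$ is not constant. Indeed, by (F4) its linear part in the actions is a nonzero multiple of $4(\sum k_n)\sum I_m-2\sum k_nI_n$, which does not vanish for $k\neq0$.

Let $V_N$ be the space of trigonometric polynomials of degree at most $N$. Let $A_N$ be the open set of those $u$ for which $k\cdot\omega$ is not constant on $u+V_N$. The union of the $V_N$ is dense, so the $A_N$ cover $H^1$.

Under a nonconstant real analytic function on $u+V_N$, the preimage of a null set of $\mathbb R$ is a Lebesgue null set. By regularity, the preimage of a null set under $k\cdot\omega$ therefore meets each $A_N$ in a set of $\mathsf Q_\ell$-measure zero. ∎

**Lemma 7.2.** *Under the assumptions of Theorem 1.2, $p_u(\lambda)\to p_{\mathsf Q}(\lambda)$ in $L^1(\mathsf Q_\ell)$ for each $\lambda\in\mathbb C_+$.*

*Proof.* Let $\Phi_r(u)=r^{-1}\int_0^r\bar us_+\,dx$ and $c=\lambda-p_{\mathsf Q}(\lambda)$. For a periodic potential, the average of $\Phi_r$ over all translates equals $\lambda-p_u$. So by stationarity,

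$$\int|p_u-p_{\mathsf Q}|\,d\mathsf Q_\ell\le\int|\Phi_r-c|\,d\mathsf Q_\ell .$$

The function $\Phi_r$ is continuous on each $\mathcal K$ and has bounded second moments. So as $\ell\to\infty$, the right hand side tends to $\int|\Phi_r-c|\,d\mathsf Q$. By the ergodic theorem, the latter tends to zero as $r\to\infty$. ∎

*Proof of Theorem 1.2.* Let $\rho_0$ bound the densities, and let $\rho>2\rho_0$. With $\mathsf Q_\ell$-probability at least $1-\rho_0/\rho$, we have $p_u\in\mathcal P_\rho$.

On this compact set, convergence at countably many points that are dense in $\mathbb C_+$ is equivalent to locally uniform convergence. So Lemma 7.2 shows that $p_{\mathsf Q}\in\mathcal P_\rho$, and that $p_u\to p_{\mathsf Q}$ in probability on the above event.

The function $p\mapsto\mathsf P_{\alpha(p)}(F)$ is continuous on $\mathcal P_\rho$, and its value at $p_u$ is $\mathsf h_u(F)$. With $\alpha=\alpha(p_{\mathsf Q})$ we obtain

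$$\limsup_{\ell\to\infty}\int\big|\mathsf h_u(F)-\mathsf P_\alpha(F)\big|\,\mathsf Q_\ell(du)\le\frac{2\rho_0}\rho\sup|F| .$$

Now let $\rho\to\infty$ and apply Lemma 7.1. ∎

## 8 Stationary Solutions

*Proof of Theorem 1.3.* Choose finite gap potentials $u_j$ with $\alpha_{u_j}\to\alpha$, such that the masses are at most $\rho$ and the supports lie in a fixed interval. Since $|\kappa-\xi|\le\sqrt\rho$, all open gaps lie in a fixed interval $[-\Lambda,\Lambda]$.

Let $u$ be any point on one of these tori, and let $Y(x,\lambda)$ be the matrix (7). It acts as $\mp1$ on the two decaying solutions, so $Y'=[A,Y]$. A phase rotation multiplies $s_\pm$ by $e^{\pm\mathrm i\varphi}$. Therefore

$$Y_{11}+\tfrac12\big(e^{\mathrm i\varphi}Y_{12}-e^{-\mathrm i\varphi}Y_{21}\big)=-\mathrm iW=\Pi/\sqrt R,$$

where $W$ and $\Pi$ belong to the potential $e^{\mathrm i\varphi}u(\cdot+x)$ on the same torus.

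The right hand side is analytic for $|\lambda|>\Lambda$ and equals $1$ at infinity. For $|\lambda|\ge2\Lambda$ it is bounded by $\prod(1+(b_j-a_j)/\Lambda)\le e^2$.

Using three values of $\varphi$, we see that $Y$ extends analytically to $|\lambda|>\Lambda$, equals $\operatorname{diag}(1,-1)$ at infinity, and is bounded by an absolute constant on $|\lambda|=2\Lambda$. The constant term at infinity of $Y'=[A,Y]$ gives

$$u(x)=-\frac1{2\pi\mathrm i}\oint_{|\lambda|=2\Lambda}Y_{12}(x,\lambda)\,d\lambda .$$

Using this formula and the equation for $Y$ in turn, we bound each $x$-derivative of $u$ in terms of $\Lambda$ alone. Equation (1) then bounds all space-time derivatives of the solutions on these tori.

So these solutions lie in one compact subset of $C^\infty(\mathbb R^2)$. Their distributions under the Haar measures are invariant under translations in $x$ and $t$. Any limit point has the required properties, by Theorem 1.1. ∎

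## Appendices

### A Liouville Lemma

**Lemma A.** *Let $\gamma$ and $D$ be real functions in $H^1_{\rm loc}(\mathbb C)$. Suppose that $\gamma$ is locally bounded with $\gamma\ge|\eta|$, and that $D$ is bounded. If $\operatorname{div}(\gamma\nabla D-D\nabla\gamma)=0$, then $D=0$.*

*Proof.* For $\tau>0$ let $v=D/(\gamma+\tau)$, so that

$$(\gamma+\tau)^2\nabla v=\gamma\nabla D-D\nabla\gamma+\tau\nabla D .$$

The vector field $\gamma\nabla D-D\nabla\gamma$ is locally square integrable. So we may test the equation with $\zeta^2v$, where $\zeta\in C_c^\infty$, and obtain

$$\int(\gamma+\tau)^2\nabla v\cdot\nabla(\zeta^2v)=\tau\int\nabla D\cdot\nabla(\zeta^2v).$$

Introduce the $L^2$-norms

$$a=\|\zeta(\gamma+\tau)\nabla v\|,\qquad b=\|D\nabla\zeta\|,\qquad c=\Big\|\frac{\tau\zeta}{\gamma+\tau}\nabla D\Big\| .$$

Then $a^2-2ab\le c\,(a+2b)$. Since $\gamma>0$ almost everywhere, $c\to0$ as $\tau\to0$. With Fatou's lemma we get

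$$\int_{\mathbb C\setminus\mathbb R}\zeta^2\gamma^2|\nabla(D/\gamma)|^2\le4\sup|D|^2\int|\nabla\zeta|^2 .$$

In the plane there are cutoff functions that equal $1$ on any given disc and have arbitrarily small Dirichlet integral. So $D/\gamma$ is constant on each half plane. As $D$ is bounded and $\gamma\ge|\eta|$, both constants vanish. ∎

### A Lemma on Random Signs

**Lemma B.** *Let $(\nu_+^j,\nu_-^j)$ be fair splittings that converge in distribution, for the vague topology, to $(\nu_+,\nu_-)$. If $\nu_+$ and $\nu_-$ almost surely have no common atom, then $(\nu_+,\nu_-)$ is a fair splitting.*

*Proof.* Let $\nu=\nu_++\nu_-$ and $\sigma=\nu_+-\nu_-$. A pair is a fair splitting if and only if, for every real $f\in C_c(\mathbb R)$,

$$\mathbb E\big(e^{\mathrm i\sigma(f)}\,\big|\,\nu\big)=C(\nu),\qquad C(\nu)=\prod_i\cos\big(r_if(x_i)\big).$$

Fix $f$ with support in the interior of a compact interval $I$. Let $\Phi\ge0$ be a bounded continuous function of $\nu$ that vanishes when $\nu(I)$ is large. Such functions determine conditional expectations, and $\mathbb E\,\Phi\,e^{\mathrm i\sigma(f)}$ passes to the limit. So it suffices to show that

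$$\mathbb E\,\Phi(\nu^j)C(\nu^j)\to\mathbb E\,\Phi(\nu)C(\nu). \tag{12}$$

Divide $I$ into intervals $I'$ of length at most $\tau$, such that the interior division points are almost surely not atoms of $\nu$. Let

$$C_\tau(\nu)=\prod_{I'}\cos\int_{I'}f\,d\nu .$$

This function is almost surely continuous at $\nu$, so (12) holds with $C_\tau$ in place of $C$.

Let $Z_\tau=\{(x,y)\in I^2:|x-y|\le\tau\}$, and let $N_\tau(\nu)$ be the $\nu\otimes\nu$-measure of $Z_\tau$ with the diagonal removed. We apply the inequality $|\cos(a+b)-\cos a\cos b|\le|ab|$ repeatedly to the atoms in each $I'$, and $1-\cos c\le c^2/2$ to the continuous part. For every measure $\nu$ this gives

$$|C(\nu)-C_\tau(\nu)|\le\sup|f|^2\,N_\tau(\nu).$$

As $\tau\to0$, we have $\mathbb E\,\Phi(\nu)N_\tau(\nu)\to0$ by dominated convergence. It remains to control $N_\tau(\nu^j)$.

For a fair splitting, the conditional expectation of $\nu_+^j\otimes\nu_-^j$ is one quarter of the part of $\nu^j\otimes\nu^j$ off the diagonal. Since $Z_\tau$ is compact, upper semicontinuity yields

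$$\begin{aligned}\limsup_j\mathbb E\,\Phi(\nu^j)N_\tau(\nu^j)&=4\limsup_j\mathbb E\,\Phi(\nu^j)\,(\nu^j_+\otimes\nu^j_-)(Z_\tau)\\&\le4\,\mathbb E\,\Phi(\nu)\,(\nu_+\otimes\nu_-)(Z_\tau).\end{aligned}$$

As there are no common atoms, $\nu_+\otimes\nu_-$ does not charge the diagonal. So the last expression tends to zero with $\tau$, and (12) follows. ∎
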